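\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\ls}{\lesssim}
\newcommand{\gen}[1]{\langle #1\rangle}
\newtheorem{thmIntro}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{remark}[theorem]{Remark}

\title{Hyperbolic groups are stable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every Gromov hyperbolic group, with or without torsion, has a stable first order theory. The argument uses no quantifier elimination, and gives in particular a new proof of Sela's theorem that free groups are stable.
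\end{abstract}

\section{Introduction}

Sela \cite{Sela8} proved that nonabelian free groups, and more generally torsion-free hyperbolic groups, are stable. These groups thereby became objects of classification theory, and one could ask about their forking relation, their definable groups and fields, and their saturated models. The theorem of Pillay and Sklinos \cite{PS} that the free group has the dimensional order property is a result of this kind.

It is natural to ask whether negative curvature alone is responsible for stability, that is, whether torsion can be allowed. Sela's proof rests on the quantifier elimination from the solution of Tarski's problem (see \cite{Sela7}, and also \cite{KM}), which as far as we know has not been extended to hyperbolic groups with torsion. For these groups there are Makanin--Razborov diagrams \cite{WR}, the existential theory is decidable \cite{DG}, hyperbolicity is a first order invariant among finitely generated groups \cite{Andre}, and there are versions of Merzlyakov's theorem \cite{Heil,AF}. Some examples with torsion are stable because they are free products of stable groups \cite{Sela10}. A torsion-free subgroup of finite index, when there is one, does not settle the matter, since a finite extension of a stable group need not be stable \cite{HS}. We prove:

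\begin{thmIntro}\label{Main}
Every hyperbolic group is stable.
\end{thmIntro}

This applies for example to all cocompact lattices in $SO(n,1)$, $SU(n,1)$ and $Sp(n,1)$, and to all hyperbolic Coxeter groups.

We work in a saturated elementary extension $\GG$ of the group together with its word metric. At each infinite scale it yields a real tree. We call a subgroup \emph{tight} if, roughly speaking, its orbit in each of these trees is dense in a subtree and it contains the elements which make this subtree overlap itself (Definition \ref{DefTight}). Theorem \ref{Main} will be obtained from:

\begin{thmIntro}\label{Tight}
Every tight subgroup of $\GG$ is an elementary subgroup.
\end{thmIntro}

In Section \ref{SecStab} we reduce Theorem \ref{Main} to Theorem \ref{Tight}, by placing two terms of an indiscernible sequence in a tight subgroup with an automorphism exchanging them. In Section \ref{SecConvex} we prove the case of Theorem \ref{Tight} in which only one scale matters, and in Section \ref{SecDescent} the general case.

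No result on Tarski's problem is used. What we quote about real trees is collected in Fact \ref{Trees}. Several ideas do come from earlier work: shortening a minimal solution is the method of Rips and Sela \cite{RS}, inserting words with small cancellation goes back to Merzlyakov \cite{Mer}, and the count of triangles in Section \ref{SecDescent} follows Dunwoody \cite{Dun} and Delzant \cite{Del}.

We end the introduction with notation and some standard facts. Virtually cyclic groups are interpretable in $(\Z,+)$, so we fix a hyperbolic group $G$ which is not virtually cyclic, with a word length $|\cdot|$ and word metric $d$. Expand the pair $(G,\Z)$ by all relations and functions, and let $(\GG,\ZZ)$ be a saturated elementary extension of cardinality $\kappa>2^{\aleph_0}$. Stability is absolute, so it is harmless to assume that one exists. \emph{Small} means of size less than $\kappa$. A \emph{model} is an elementary substructure of this expansion, identified with its group, and \emph{definable} also refers to the expansion. Formulas, types and elementary subgroups refer to the language of groups.

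We write $a\ls b$ if $a\le n(b+1)$ for some $n\in\mathbb N$, $a\approx b$ if $a\ls b\ls a$, and $a\ll b$ if $b\not\ls a$. A \emph{scale} is an infinite positive $\lambda\in\ZZ$. Put
\[
\GG_\lambda=\{g:|g|\ls\lambda\},\qquad P_\lambda=\{g:|g|\ll\lambda\},\qquad H_\lambda=H\cap\GG_\lambda .
\]
For finite $\lambda$ we have $\GG_\lambda=G$. At a given scale $\lambda$, the elements of $P_\lambda$ are \emph{short} and the other elements of $\GG_\lambda$ are \emph{long}. The set $T_\lambda=\GG_\lambda/P_\lambda$, with the standard part of $d/\lambda$ as metric, is a real tree with base point $o=P_\lambda$. Arcs are compact and nondegenerate, and two subtrees \emph{overlap} if they share an arc. For a finite set or tuple $S$, let $|S|$ be the sum of the lengths, $S^x=x^{-1}Sx$, and $\|S\|=\min_x|S^x|$. An \emph{axial subgroup} is a maximal infinite virtually cyclic subgroup in the sense of the expansion.

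\begin{fact}\label{Basic}\
\begin{itemize}
\item[(i)] Finite subgroups of $\GG$ have bounded order, and every infinite subgroup has an element of infinite order. Such an element $g$ lies in a unique axial subgroup $E$. This subgroup is self-normalizing, it has an axis $\ell$, and $|g^x|\approx\|g\|+d(x,\ell)$. One can write $E=Fc^{\ZZ}$ with $F$ finite and $c^{\ZZ}$ normal. We call $(F,c)$ a \emph{frame} and $\|c\|$, which is well defined up to $\approx$, the \emph{period} of $E$.
\item[(ii)] For every $S$ there is $x$ with $|x|\le C|S|$ and $|S^x|\le C\|S\|$, where $C\in\mathbb N$ depends only on the number of elements of $S$.
\item[(iii)] If $d(1,\ell)\ls\lambda$ and the period is $\ll\lambda$, then $\ell$ defines a line $L_E$ in $T_\lambda$, called \emph{periodic}. It is the fixed set of $c$, and its setwise stabilizer $E_\lambda$ acts transitively on it. The lines of distinct axial subgroups do not overlap.
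\item[(iv)] Call an arc \emph{periodic} if it lies in a periodic line. Only finitely many elements of $\GG_\lambda$ map a given nonperiodic arc into a given finite subtree.
\item[(v)] A finite group $K$ fixing an arc $J$ moves the vertices of a geodesic representing an interior subarc by a bounded amount. Hence there is an embedding $K\to G$ such that each interior point of $J$ is of the form $xo$, with $k\mapsto k^x$ equal to this embedding.
\end{itemize}
\end{fact}

Items (iii)--(v) are the usual analysis of arc stabilizers in limits of hyperbolic groups, as in \cite[Section 1]{WR}. For (iv), infinitely many such elements would give infinitely many which shift the arc along itself by less than any given $\epsilon$. All but finitely many of these have infinite order and an axis following most of the arc. They therefore lie in a single axial subgroup, whose period is $\ll\lambda$.

We call a finite set $S$ \emph{rigid} if $\gen S$ is infinite and lies in no axial subgroup. A rigid set fixes no arc at any scale. Consequently
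\begin{equation}\label{rigid}
S\text{ rigid and }|S^x|,|S^{x'}|\ls\nu\quad\Longrightarrow\quad d(x,x')\ls\nu .
\end{equation}

\section{Stability}\label{SecStab}

The goal of this section is to deduce Theorem \ref{Main} from Theorem \ref{Tight}. When the scale $\lambda$ is understood, $T_H$ denotes the convex hull of $H_\lambda o$ in $T_\lambda$.

\begin{definition}\label{DefTight}
Let $G\le H\le\GG$. An axial subgroup is \emph{over $H$} if it has a frame $(F,c)$ in $H$ such that $\{p:c^p\in H\}$ is pure in $\ZZ$. We say that $H$ is \emph{tight} if the following hold, for all scales $\lambda$.
\begin{itemize}
\item[(T1)] For every finite $S\subset H$ there is $x\in H$ with $|x|\ls|S|$ and $|S^x|\ls\|S\|$.
\item[(T2)] The orbit $H_\lambda o$ is dense in $T_H$, and contains the projection of $o$ on each periodic line overlapping $T_H$.
\item[(T3)] Every $g\in\GG_\lambda$ which maps a nonperiodic arc of $T_H$ into $T_H$ lies in $H$.
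\item[(T4)] An axial subgroup is over $H$ if it contains an element of $H$ of infinite order, or if its line overlaps $T_H$.
\end{itemize}
A subgroup $H\ge G$ of a model $\cN$ is \emph{full in $\cN$} if it satisfies (T1), its orbits are dense in the trees $T_H$, and it contains every $g\in\cN_\lambda$ such that $gT_H$ overlaps $T_H$. We say that $H$ is \emph{convex} if $H_\lambda o=T_H$ for all $\lambda$, and \emph{closed} if it is convex and full in $\GG$.
\end{definition}

Models are tight, and an axial subgroup is over a model exactly when it is definable over it. By Fact \ref{Basic}(iv), two segments call for only countably many elements in (T3). So every countable subset of a tight group lies in a countable tight subgroup, and every countable subset of a convex tight group lies in a small convex tight subgroup. If $H$ is closed, so are $H_\lambda$ and $H\cap P_\lambda$.

\begin{lemma}\label{FullTight}
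If $H$ is full in a model $\cN$, then $H$ is tight.
\end{lemma}
\begin{proof}
An element as in (T3) is algebraic over $\cN$, so it lies in $\cN$ and then in $H$. If $L_E$ overlaps $T_H$, then $E$ is over $\cN$, and $E\cap\cN_\lambda$ is generated by elements which make $T_H$ overlap itself. This group is transitive on $L_E$, since multiplication by any real number, rounded, is a function of the expansion. This gives (T2). Finally let $g\in H\cap E$ have infinite order. By (T1) we may assume $|g|\ls\|g\|$. Either $g\in G$, or its axis in $T_{|g|}$ lies in $T_H$. In both cases $E\cap\cN_{|g|}\le H$. So $H$ contains a frame, and $\{p:c^p\in H\}$ is a convex subgroup of the integers of $\cN$, hence is pure.
\end{proof}

Call an element $c$ of infinite order \emph{primitive} if $\|c\|$ is comparable to the period of its axial subgroup.

\begin{lemma}\label{Prim}
Let $H\ge G$ satisfy (T1) and (T3). Let $c\in H$ be primitive with $|c|\ls\|c\|$, and let $E$ be its axial subgroup.
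\begin{itemize}
\item[(i)] If $u$ conjugates the axial subgroup of a primitive $c'\in H$ onto $E$, and $|c'|,|u|\ls\|c\|$, then $u\in H$. In particular $H$ contains all elements of $E$ of length $\ls\|c\|$, among which are a frame and all the primitive elements.
\item[(ii)] For each $a\in H$ there is $c^p\in H$ with $d(c^p,a)\ls|c^a|$.
\end{itemize}
Moreover, axial subgroups over $H$ which are conjugate in $\GG$ are conjugate in $H$.
\end{lemma}
\begin{proof}
(i) We may assume that $\|c\|$ is infinite. At this scale $u$ matches the axes of $c$ and $c'$, which lie in $T_H$. They are not periodic lines because $c$ is primitive, so (T3) applies.

(ii) By (T1) there is $a'\in H$ with $d(a,a')\ls|c^a|$ and $|c^{a'}|\ls\|c\|$. Then $a'=c^pu$ with $|u|\ls\|c\|$, and $u\in H$ by (i).

For the last statement, bring both axes close to $1$ by (T1), shorten the conjugator by a power of $c$, and use (i).
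\end{proof}

We will enlarge tight groups in two situations.
\begin{itemize}
\item[(I)] $A$ is a tight subgroup of a model $\cN$. Here all mention of $B$ and $M$ below is to be ignored.
\item[(II)] $(w_i)_{i\in I}$ is a sequence of tuples, indiscernible in the expansion, where $I=I_0+I_1+I_2+I_3$ is a sum of four copies of $\mathbb Q$. The models $\cN$, $A$, $B$, $M$ are the definable closures of the $w_i$ with $i$ in $I$, $I\setminus I_2$, $I\setminus I_1$, $I_0\cup I_3$ respectively. Thus $A\cap B=M$.
\end{itemize}

In (II), let $C$ be one of $A,B,M$ and let $J$ be the interval of indices omitted in $C$. An element of $\cN$ can be written $z=z(\bar\imath)$, the value of a $C$-definable function at the terms indexed by an increasing tuple $\bar\imath$ in $J$. Given finitely many parameters from $C$, there is an open interval, extending $J$ on both sides, in which $\bar\imath$ can be moved without changing any statement about these parameters. We call the tuples in this interval \emph{near}, and we shrink the interval whenever new parameters appear. We write $\bar s<\bar t$ if all of $\bar s$ precedes all of $\bar t$.

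\begin{lemma}\label{Indisc}
In situation (II) the following hold.
\begin{itemize}
\item[(i)] For $z$ as above there is $m_0\in C$ which is within $2d(z(\bar s),z(\bar t))$ of $z(\bar s)$ and of $z(\bar t)$, for all near $\bar s<\bar t$.
\item[(ii)] Let $\Gamma$ be $C$, or $C\cap E$ with $E$ over $C$. Then $z$ has a \emph{nearest point} $\gamma\in\Gamma$, in the sense that $d(z,\gamma')\ge(1-\epsilon)d(z,\gamma)$ for all $\gamma'\in\Gamma$ and all real $\epsilon>0$.
\item[(iii)] If $g\in\cN_\lambda$ maps a nonperiodic arc of $T_B$ into $T_A$, then $g\in AB$.
\item[(iv)] Write $a\in A$ as $a(\bar\imath)$ over $M$. Suppose that the elements $a(\bar s)^{-1}a(\bar t)$, taken along an infinite increasing sequence of near tuples, include no rigid set. Then $a\in M$, or $a\in M(E\cap A)$ for some $E$ over $M$. The same holds for $B$.
\end{itemize}
\end{lemma}
\begin{proof}
(i) By indiscernibility and symmetry we may assume that $d(z(\bar r),z(\bar s))\le d(z(\bar s),z(\bar t))$ whenever $\bar r<\bar s<\bar t$. Take $m_0=z(\bar r)$ with $\bar r$ to the left of $J$.

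(ii) For $m\in C$ the distance $d(m,z(\bar t))$ is monotone in $\bar t$. So on one side of $\bar\imath$ it is at most $d(m,z)$, and (i) gives $d(m_0,z)\le4d(m,z)$. If $\gamma_0\in\Gamma$ is closest to $m_0$, then $\rho=d(z,\gamma_0)\le9d(z,\gamma')$ for all $\gamma'\in\Gamma$. If $\rho$ is finite the minimum is attained. If $\rho$ is comparable to no length in $C$, then $\gamma_0$ will do. Otherwise look at the tree at scale $\rho$ based at $\gamma_0$. The points $z(\bar t)$ along an increasing sequence are equidistant there. So they have a centre $m_1$, the median of any three of them, which is represented by an element of $C$. Any $m\in C$ in this tree is equidistant from the near $z(\bar t)$, so $m_1\in[m,z]$. Take $\gamma$ closest to $m_1$.

(iii) We may assume that the two arcs lie in $[o,bo]$ and $[o,ao]$, with $a\in A$ and $b\in B$ long. Moving the indices of $a$ into $I_0$ shows that $\lambda$ can be taken in $M$. Write $g=g(\bar\imath,\bar\jmath)$ over $M$, with $\bar\imath$ in $I_1$ and $\bar\jmath$ in $I_2$ including the indices of $a$ and $b$. Choose near $\bar s$ in $I_0$ and $\bar t$ in $I_3$. By indiscernibility
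\[
k=g(\bar\imath,\bar\jmath)^{-1}\,g(\bar\imath,\bar t)\,g(\bar s,\bar t)^{-1}\,g(\bar s,\bar\jmath)
\]
fixes the given arc, so $k\in B$. Since $g(\bar\imath,\bar t)\in A$ and the last two factors lie in $B$, we get $g\in AB$.

(iv) If $a\notin M$, the $a(\bar t)$ are distinct. So the given elements generate an infinite subgroup of an axial subgroup $E$. By indiscernibility $E$ does not depend on the tuples. Hence it is over $M$, and it contains $a(\bar s)^{-1}a$ for near $\bar s$ in $I_0$.
\end{proof}

We note a consequence of (T3) and (iii), for $X,X'\in\{A,B\}$ and $v\in\cN$:
\begin{equation}\label{conj}
S\subset X'\text{ rigid and }vSv^{-1}\subset X\quad\Longrightarrow\quad v\in XX'.
\end{equation}
Indeed, by (T1) we may assume that both sets have length $\ls\rho=\|S\|$, and then $|v|\ls\rho$ by \eqref{rigid}. If $\rho$ is infinite, the minimal subtree of $\gen S$ in $T_\rho$ is not a periodic line, and $v$ maps it from $T_{X'}$ into $T_X$.

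In either situation, let $\cE$ be a set of representatives for the conjugacy classes of axial subgroups over $A$ or over $B$. We choose each one over $A$ or $B$, with a frame of length $\ls$ its period, and we identify it with its intersection with $\cN$. In (II) we take the representative over $M$ whenever possible. Moving indices shows that this is possible if the class has members over both $A$ and $B$. We declare $A$ and $B$ \emph{adjacent}, and we declare $X\in\{A,B\}$ adjacent to each $E\in\cE$ which is over $X$.

\begin{proposition}\label{Comb}
Let $H$ be generated by $A$, $B$ and the members of $\cE$.
\begin{itemize}
\item[(a)] $H$ is the free product of these groups, modulo the identification of the two copies of $X\cap X'$ for each adjacent pair $X,X'$.
\item[(b)] Every $g\in H$ is a product of elements of these groups of length $\ls|g|$.
\item[(c)] $H$ is full in $\cN$.
\end{itemize}
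\end{proposition}
\begin{proof}
Let $\tilde H$ be the group presented in (a). A \emph{word} is a finite sequence of letters, each taken from a specified one of the groups (its \emph{type}), with consecutive types adjacent. Trivial letters are allowed. A word is either cyclic, or linear with first and last letters of type $A$. Its \emph{vertices} are its partial products. For a cyclic word with product $g$ they form a bi-infinite $g$-periodic sequence. A vertex between letters of types $X,X'$ can be \emph{moved}, that is, multiplied on the right by an element of $X\cap X'$.

Order words by their number of letters, and then by their number of letters of type $A$ or $B$. A word is \emph{reduced} if it is minimal among those representing the same element, or conjugacy class, of $\tilde H$. A letter $x$ of a reduced word, with neighbours of types $X$ and $X'$, satisfies the following conditions and their symmetric versions.
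\begin{itemize}
\item[(R1)] If $x$ has type $E\in\cE$, then $x\notin(X\cap E)(E\cap X')$. So $|x|\gg$ the period of $E$.
\item[(R2)] If $x$ has type $A$ and $X,X'\in\cE$, then $X^x\ne X'$.
\item[(R3)] If $x$ has type $A$, $X\in\cE$ and $X'=B$, then $X^x$ is not over $M$.
\item[(R4)] If $x$ has type $A$ and $X=X'=B$, then $x\notin M$, and $x\notin M(E\cap A)M$ for $E\in\cE$ over $M$.
\end{itemize}
Indeed, otherwise $x$ can be absorbed by its neighbours or, in the last case, replaced by a letter of type $E$. For (R3), note that $X$ would be over $M$ and $x\in(X\cap A)M$.

Given a reduced word and a \emph{centre} $z\in\cN$, we \emph{place} its vertices as follows. In (II), each movable vertex (of one period, if the word is cyclic) goes to a position nearest to $z$, by Lemma \ref{Indisc}(ii).

In (I) the placement does not depend on $z$. Let $x$ have type $A$ and neighbours of types $E,E'$, with frame generators $c,c'$, and put $\rho=\|\{c,xc'x^{-1}\}\|$. By (T1) and Lemma \ref{Prim}(ii) we can move the two ends of $x$ so that $|x|\ls\rho$. If $\rho$ is comparable to one of the periods, $x$ is much shorter than a neighbour, by (R1). If not, $L_E$ and $xL_{E'}$ are disjoint in $T_\rho$. Then (T2) and Lemma \ref{Prim}(ii) let us arrange that $[o,xo]$ is the bridge between them. The first and last letters of a linear word are treated in the same way, using the generators of $G$ for the missing frame and a point for the missing line.

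Suppose that the \emph{heights} of the vertices, their distances to $z$, are $\ls\mu$. For a cyclic word with product $g$, suppose also that $|g^z|\ll\mu$. The word traces a path in the tree at scale $\mu$ based at $z$. A \emph{peak} is a subword $xvx'$ such that $x,x'$ are long letters, $v$ is a possibly empty string of short letters, and the vertices between $x$ and $x'$ lie at a point of maximal height in this tree.

\medskip\noindent\emph{Claim 1.} Let $xvx'$ be a peak of a placed reduced word, with $x,x'$ of types $X,X'$. Then $v$ has at least two letters. Moreover, either $X,X'\in\{A,B\}$ and $v\in XX'$, or $v\in XEX'$ for some $E\in\cE$ which is adjacent or equal to each of $X,X'$.

\noindent\emph{Proof of Claim 1.} Translate the end of $x$ to $1$. The segments $[o,x^{-1}o]$ and $v[o,x'o]$ both start towards the centre, so they share an initial arc $J$. If $J$ is not periodic, then $X,X'\in\{A,B\}$ and $v\in XX'$, by (T3) or Lemma \ref{Indisc}(iii). If $J\subset L_{E'}$, then $E'$ is conjugate to a member of $\cE$ by an element of $X$, and $E'^{\,v}$ is conjugate to the same member by an element of $X'$. So $v\in XEX'$.

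The arc $J$ does not overlap the line of a letter from $\cE$ next to $x$ or $x'$ in the peak. In (I) this follows from the placement. In (II), a translation along that line would move the vertex between the two letters closer to $z$. So if $v$ is empty then $\{X,X'\}=\{A,B\}$. Moving the indices of $x$ outside $I_1\cup I_2$ then shows that $J\subset T_M$, and again the vertex can be moved closer to $z$. Hence $v$ is not empty.

Suppose that $v$ is a single letter of type $A$, the case of $B$ being symmetric. If $X,X'\in\cE$, we contradict (R2). If $X\in\cE$ and $X'=B$, then $X^v$ is over $A$ and over $B$, hence over $M$, which contradicts (R3). Let $X=X'=B$. If $J$ is not periodic, then $v\in A\cap B=M$. If $J\subset L_{E'}$, then $E'$ and $E'^{\,v}$ are over $B$. Hence $v(\bar s)^{-1}v(\bar t)\in E'^{\,v}$ for near tuples in $I_0\cup I_1$, and Lemma \ref{Indisc}(iv) applies. In both cases we contradict (R4).

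Suppose finally that $v$ is a single letter of type $E_1\in\cE$. If $J\subset L_{E'}$ then $E'\ne E_1$, and we apply \eqref{conj} to primitive elements of $E_1$ and $E'^{\,v}$. So $v\in XX'$ in every case. If $X=X'$ this contradicts (R1). If $v=ab$ with $a\in A$ and $b\in B$, move the indices of $b$ into $I_3$ to obtain $b'\in M$. As $E_1$ is over $M$, we have $v=(ab')(b'^{-1}b)\in(A\cap E_1)(E_1\cap B)$, which contradicts (R1) too. The claim is proved.

\medskip\noindent\emph{Claim 2.} A reduced cyclic word with at least two letters has a vertex with a possible position $z_0$, called an \emph{anchor}, such that in every placement with all letters of length $\le\nu$ this vertex is at distance $\ls\nu$ from $z_0$.

\noindent\emph{Proof of Claim 2.} In (I) there is nothing to prove. In (II), take a letter $a$, say of type $A$. If both its neighbours come from $\cE$, move its ends as in (I), and use (R1), (R2) and \eqref{rigid}.

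Otherwise we may assume that the next letter has type $B$. Translate so that the possible positions of the end of $a=a(\bar\imath)$ are the elements of $M$, and let $m$ be its position in the given placement. If the previous letter has type $B$, consider the elements $a(\bar s)^{-1}a(\bar t)$. If it has type $E$, with frame generator $c$, consider the elements $c(\bar t)^{a(\bar t)}$. By monotonicity, for near tuples on one side of $\bar\imath$, their conjugates by $m$ have length $\ls\nu$. By (R4) and Lemma \ref{Indisc}(iv), or by (R3), a fixed number of consecutive tuples yields a rigid set $S$ of such elements. Let $z$ be a definable function of these tuples which minimizes $|S^z|$. By \eqref{rigid}, its values on that side of $\bar\imath$ are at distance $\ls\nu$ from $m$. So is the point $m_0$ of Lemma \ref{Indisc}(i), which does not depend on the placement. This proves the claim.

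\medskip
(a) Take a minimal cyclic word which is trivial in $H$ but not in $\tilde H$. It is reduced and has $n\ge2$ letters. Place it with centre $z_0$. The maximal height $\mu$ is infinite by (R1) and (R4), so there is a peak. Place it again, with centre a vertex of this peak. By Claim 2 the heights are not all $\ll\mu$. So there is a second peak at the same scale, and its top vertices are distinct from those of the first. Each peak has at least three top vertices. Hence the string $v$ of the first has at most $n-4$ letters, and the relation supplied by Claim 1 is a cyclic word with fewer than $n$ letters. It therefore holds in $\tilde H$. Substituting it for $v$ shortens our word, a contradiction.

By (a) and Claim 1, a placed reduced word has no peak.

(b) Place a reduced linear word for $g$ with centre $1$. Since there is no peak, all heights are $\ls|g|$.

(c) By (b), $T_H$ is the union of the $H_\lambda$-translates of $T_A$, $T_B$ and the periodic lines $L_E$ with $E\in\cE$. So $H_\lambda o$ is dense in it. The first paragraph of the proof of Claim 1 shows that $H$ contains every $g\in\cN_\lambda$ such that $gT_H$ overlaps $T_H$. It remains to prove (T1).

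We first show that each $g\in H$ of infinite order has an $H$-conjugate of length $\ls\|g\|$. This is clear if $g$ is conjugate to a letter. Otherwise we may assume that $g$ is the product of a reduced cyclic word, with anchor $z_0\in H$. Suppose that $\nu=|g^{z_0}|\gg\|g\|$. Place the word with centre the midpoint $z$ of $[z_0,gz_0]$, so that $|g^z|\ll\nu$, and let $\mu$ be the maximal height in a period. If $\nu'$ is the maximal length of a letter, Claim 2 gives $\nu\ls\nu'$ and then $\mu\approx\nu'$. So there is a peak, which is impossible.

Now let $\gen S$ contain such an element $g$, let $x\in H$ satisfy $|g^x|\ls\|g\|$, and let $S'\supset S$ be a finite subset of $H$. By Fact \ref{Basic}(i),(ii) in $\cN$, there is $p$ such that $x'=g^px$ satisfies $|S'^{x'}|\ls\|S'\|$ and $d(x,x')\ls\nu=|S'^x|$. If $\nu\ls\|S'\|$ we take $p=0$. Otherwise, in the tree at scale $\nu$ based at $x$, the set $S'$ fixes $x'$ and does not fix $x$. So some segment $[x,sx]$ with $s\in S'$ overlaps the periodic line of $g$, and hence $g^p\in H$. Apply this first with $S'$ the union of $S$ and the generators of $G$, which gives $|x'|\ls|S|$ by \eqref{rigid}, and then with $S'=S$. We obtain (T1) for $S$.

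Finally let $\gen S$ be finite and $\rho=|S|$. In (I), $H$ is the amalgam of $A$ with the groups $E$ along the $A\cap E$. By (b), the $H_\rho$-translates of the fundamental star form a subtree of the Bass--Serre tree. So $S$ is conjugate in $H_\rho$ into $A$ or some $E$. A finite subgroup of $E$ is conjugated into $E\cap A$ by a power of $c$ of length $\ls\rho$, and we conclude by (T1) for $A$. In (II), let $X^+$ be generated by $X$ and the members of $\cE$ over $X$. Then $H=A^+*_{M^+}B^+$ by (a), and the same argument reduces us to (I).
\end{proof}

\begin{proposition}\label{Reduction}
If every tight subgroup of $\GG$ is elementary, then $G$ is stable.
\end{proposition}
\begin{proof}
Otherwise there are a formula $\phi$ and a sequence as in (II) such that $\phi(w_i,w_j)$ holds exactly when $i<j$. An order isomorphism $I_1\to I_2$ induces an isomorphism $\sigma:A\to B$ over $M$. Choose $\cE$ so that $\sigma$ matches its members over $A$ with its members over $B$.

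Write $Z(X)$ for the integers of a model $X$, and $V(X)$ for the $\mathbb Q$-vector space of those divisible by all positive standard integers. Moving indices shows that $Z(X)=Z(M)+V(X)$ for $X=A,B,\cN$. Also $V(A)\cap V(B)=V(M)$. So we can write $Z(A)=Z(M)\oplus W$ and $Z(\cN)=Z(M)\oplus W\oplus\sigma W\oplus W'$. Hence some automorphism $\varsigma$ of the group $Z(\cN)$ extends both $\sigma$ and $\sigma^{-1}$.

For $E\in\cE$ with a frame $(F,c)$ in $A$, chosen in $M$ if possible, the map $fc^p\mapsto\sigma(f)\sigma(c)^{\varsigma(p)}$ is an isomorphism $E\to\sigma E$. It agrees with $\sigma$ on $E\cap A$, and with $\sigma^{-1}$ on $E\cap B$ if $E$ is over $M$. On the remaining members of $\cE$ we use the inverse maps. By Proposition \ref{Comb}(a) we obtain an automorphism of $H$, which exchanges some $w_i$ and $w_j$ with $i\in I_1$ and $j\in I_2$. But $H$ is tight, hence elementary, so $\phi(w_i,w_j)$ implies $\phi(w_j,w_i)$. This is a contradiction.
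\end{proof}

\section{Shortening at one scale}\label{SecConvex}

In this section we fix a scale $\lambda$ and write $T=T_\lambda$ and $P=P_\lambda$. For a subtree $Y$, put $Y^*=\{x\in\GG_\lambda:xo\in Y\}$. A \emph{piece} of $Y$ is an element $x^{-1}x'$ with $x,x'\in Y^*$. For a nonempty family $\cY$ of subtrees, let $B(\cY)$ be the group generated by their pieces. It consists of the $g$ such that $[o,go]$ is covered by finitely many translates of arcs or points of members of $\cY$. The groups $B(\cY)$ are exactly the convex groups between $P$ and $\GG_\lambda$.

\begin{proposition}\label{Shorten}
Let $\bar x,\bar y$ be finite tuples in $\GG_\lambda$. Let $Y_0$ be the convex hull of $o$ and $\bar xo$, and $Y$ that of $Y_0$ and $\bar yo$. If $\bar y$ is not contained in $B(Y_0)$, there is an isomorphism $h$ from $B(Y)$ onto some $B(Y')$ which fixes $\bar x$ and satisfies $|h(\bar y)|<|\bar y|$.
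\end{proposition}

We will use this through the following consequence.

\begin{corollary}\label{Convex}
Every convex group $B$ with $P_\lambda\le B\le\GG_\lambda$ is an elementary subgroup of $\GG$. If $U\subset B$ is small and $\bar y$ is a tuple in $\GG_\lambda$ not contained in $B$, then $tp(\bar y/U)$ has a realization $\bar y'$ with $|\bar y'|<|\bar y|$.
\end{corollary}
\begin{proof}
We show by induction on $k$ that $\Pi_k$ formulas are absolute for all these groups, at all scales. It suffices to show that a satisfiable $\Pi_k$ formula $\phi(\bar x,\bar y)$ with $\bar x$ in $B$ has a solution in $B$. Take a solution $\bar y$ of minimal length, and work at the scale $\max(\lambda,|\bar y|)$. An isomorphism as in the proposition would preserve $\phi$, by the induction hypothesis. So $\bar y$ lies in $B(Y_0)$. This excludes $|\bar y|\gg\lambda$, as $Y_0$ would then be a point, and it gives $\bar y\in B$. The second statement follows from the first, the proposition, and saturation.
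\end{proof}

The isomorphisms will be defined on pieces.

\begin{lemma}\label{Pieces}
Suppose we are given maps $F:Y^*\to\GG$ for $Y\in\cY$, such that $x^{-1}x'\mapsto F(x)^{-1}F(x')$ is a well defined map on the set of all pieces. Then this map extends to a homomorphism on $B(\cY)$.
\end{lemma}
\begin{proof}
Write $g$ as a product of pieces by subdividing $[o,go]$, and send it to the product of their images. Subdividing a piece does not change the result, and any two subdivisions have a common refinement. Multiplicativity follows by cutting the tripod with ends $o,go,gg'o$ at its centre.
\end{proof}

An action of $\Gamma$ on a nondegenerate real tree is \emph{indecomposable} \cite{Gui} if, for all arcs $I,J$, there is a chain of $\Gamma$-translates of $I$, each overlapping the next, which covers $J$. Such an action is minimal, and its image under a morphism of trees is indecomposable \cite[Lemma 1.19]{Gui}. An action is of \emph{surface type} if, modulo its kernel, it is dual to an arational measured foliation on a compact $2$-orbifold. It is then indecomposable.

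\begin{fact}\label{Trees}\
\begin{itemize}
\item[(i)] \cite[Theorem I.1]{GL}, \cite[Proposition 1.25]{Gui}. Let $Y\subset T$ be a finite subtree and let $g_1,\dots,g_n\in\GG_\lambda$ satisfy $Y\cap g_j^{-1}Y\neq\emptyset$. The free group $\Phi$ on $\gamma_1,\dots,\gamma_n$ acts on a real tree $R_0=\Phi Y$ containing $Y$, in which $\gamma_j$ agrees with $g_j$ on $Y\cap g_j^{-1}Y$. The inclusion of $Y$ extends to a morphism $R_0\to T$, equivariant for $\gamma_j\mapsto g_j$. The tree $R_0$ is a finite graph of actions whose nondegenerate vertex trees are edges without interior branch points, or indecomposable trees for finitely generated groups.
\item[(ii)] \cite[Theorem 5.1]{Gui}. Let a finitely generated group act minimally and nontrivially on a real tree with trivial arc stabilizers. If it has no free splitting relative to a given finite family of elliptic subgroups, the tree is a graph of actions which are simplicial, of surface type, or actions on lines with dense orbits.
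\item[(iii)] \cite[Theorem 5.3]{Hor}. Let a countable group $G_1*\dots*G_k*F_r$ act minimally on a real tree $Z$ with trivial arc stabilizers, each $G_i$ being elliptic. There are simplicial metric trees with trivial edge stabilizers, whose nontrivial vertex stabilizers are the conjugates of the $G_i$, which admit equivariant $1$-Lipschitz maps to $Z$, and whose translation lengths converge to those of $Z$.
\item[(iv)] \cite[Section 5]{RS}, \cite[Section 4]{WR}. Let $\Gamma$ have an action of surface type on $Z$, with finite kernel $C$. For a finite $S\subset\Gamma$, $z\in Z$ and $\epsilon>0$, there is an automorphism $\alpha$ of $\Gamma$ with $d(z,\alpha(s)z)<\epsilon$ for all $s\in S$, which is the identity on $C$ and a conjugation on each point stabilizer.
\end{itemize}
\end{fact}

In (iv) the usual conclusion concerns the boundary subgroups. The conditions on $C$ and on the finite point stabilizers define a subgroup of finite index among those automorphisms, and are obtained by enlarging $S$.

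\begin{lemma}\label{Dicho}
Let a finitely generated $\Gamma\le\GG_\lambda$ act indecomposably on a subtree $Z\subset T$ which is not a periodic line. Then no arc of $Z$ is periodic, the kernel $C$ is finite, and $\bar\Gamma=\Gamma/C$ has trivial arc stabilizers. Let $\cP$ be a finite family of elliptic subgroups. If the action is not of surface type, then $\bar\Gamma=G_1*\dots*G_k*F_r$, where the $G_i$ are elliptic and each nontrivial image of a member of $\cP$ is conjugate into some $G_i$.
\end{lemma}
\begin{proof}
A chain of overlapping periodic arcs stays in one line, so no arc of $Z$ is periodic. Arc stabilizers are therefore finite, of bounded order. One of maximal order is unchanged along chains of translates of its arc. So it equals $C$, and hence so do all the others.

Take a Grushko decomposition of $\bar\Gamma$ relative to $\cP$, and suppose that a factor $G_1$ is not elliptic. By Fact \ref{Trees}(ii), some subgroup of $G_1$ acts indecomposably on a subtree $Z'$. We claim that $gZ'$ does not overlap $Z'$ when $g\notin G_1$ (compare \cite{Rey}).

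Suppose that $I$ is a common arc. By indecomposability there is a finite subset of $G_1\setminus\{1\}$ such that each point of $I$ is sent into $I$ by at least two of its elements. There is a similar subset of $gG_1g^{-1}$. The two groups generate their free product. So alternating products of length $n$ give $2^n$ distinct elements which send a given point of $I$ into $I$, through points of $I$. Outside a countable set points have trivial stabilizer, so we may assume that the $2^n$ images are distinct. But each step acts on the coordinate of $I$ by one of finitely many maps $t\mapsto\pm t+a$, so the number of images is polynomial in $n$. This proves the claim.

Any $g$ admits an arc overlapping both $Z'$ and $gZ'$. Covering it by a chain of translates of an arc of $Z'$, we find that $g\in G_1$. Thus $G_1=\bar\Gamma$, and $Z$ is a single vertex tree in Fact \ref{Trees}(ii). It is not a line, by Fact \ref{Basic}(iv), so it is of surface type.
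\end{proof}

A \emph{surface tree} is a subtree $Z$ as in the lemma whose action is of surface type. It is \emph{maximal} if its group $\Gamma$ contains every $g\in\GG_\lambda$ such that $gZ$ overlaps $Z$.

\begin{lemma}\label{MaxSurf}
Every surface tree is contained in a maximal one.
\end{lemma}
\begin{proof}
If $gZ$ overlaps $Z$, then $\Gamma'=\gen{\Gamma,g}$ acts indecomposably on $\Gamma'Z$. The group $\bar\Gamma$ is not elliptic and has no free splitting relative to its boundary subgroups. So Lemma \ref{Dicho}, applied with these subgroups, shows that $\Gamma'Z$ is a surface tree. The boundary subgroups of $\Gamma$ are infinite and elliptic, so they lie in boundary subgroups of $\Gamma'$. An injection of surface groups which respects boundaries has image of finite index. Hence $[\Gamma':\Gamma]$ is finite, and it equals $\chi(\Gamma)/\chi(\Gamma')$. The Euler characteristics of hyperbolic $2$-orbifolds are bounded away from $0$ and the kernels have bounded order, so the process stops.
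\end{proof}

\begin{lemma}\label{Generic}
Let $C\le G$ be finite, with centralizer $D$ not virtually cyclic. There is a finite $C_1\ge C$ in $G$, normalized by $D$, with the following property. For each finite subtree $Y\subset T$ and each real $l>0$ there is $\tau$ centralizing $C_1$ such that $d(o,\tau o)=l$, no translate of $[o,\tau o]$ overlaps $Y$, and $g[o,\tau o]$ overlaps $[o,\tau o]$ only if $g\in C_1$.
\end{lemma}
\begin{proof}
Let $C_1$ be the intersection of the maximal virtually cyclic subgroups of $G$ which meet $D$ in an infinite group. It is the intersection of finitely many of them, $E_1,\dots,E_r$, with $r\ge2$. Choose $f_i\in D$ generating an infinite normal subgroup of $E_i$ and centralizing $C_1$, such that the $f_i$ are a basis of a quasiconvex free group. In the expansion, consider a random positive word in the $f_i$ of length $n\approx\lambda$.

Fix a real $\epsilon>0$. Consider the event that some subword of length $\ge\epsilon n$ equals, up to bounded factors on both sides, a subsegment of one of finitely many geodesics representing $Y$, or a disjoint subword, or the inverse of one of these. There are polynomially many choices, each of probability at most $r^{-\epsilon n}$. So this event has infinitesimal probability. So does the event that some subword of length $\ge\epsilon n$ omits a given standard positive word. By saturation some word avoids all these events, and we take for $\tau$ a prefix of the right length.

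No translate of $[o,\tau o]$ overlaps $Y$. If $g[o,\tau o]$ overlaps $[o,\tau o]$, then $g$ moves no subarc onto a disjoint one, so it fixes the overlap. In particular no subarc is periodic. Thus $g$ has finite order, and it moves the vertices along the overlap by a bounded amount. Let $x$ be a prefix of $\tau$ in the overlap which is followed by $f_1^m\cdots f_r^m$, with $m$ large. Two of the conjugates of $g^x$ by powers of $f_1$ coincide, so $g^x$ lies in $E_1$ and commutes with $f_1$. The same then holds for $f_2,\dots,f_r$. Hence $g^x\in C_1$, and $g\in C_1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Shorten}]
Call an arc \emph{tame} if it is a finite union of arcs, each lying in a translate of $Y_0$, a periodic line, or a maximal surface tree.

\medskip\noindent\emph{Case 1: all arcs of $Y$ are tame.} Periodic lines and maximal surface trees are indecomposable under their stabilizers, and their distinct translates do not overlap. It follows that two such trees which overlap are equal. Since $\bar y$ is not in $B(Y_0)$, one of them, say $Z$, overlaps $Y$ and overlaps no translate of $Y_0$. Let $\Gamma$ be its stabilizer. Then $B(Y)=B(\cY)$, where $\cY$ consists of $Z$, $Y_0$, and finitely many arcs no translate of which overlaps $Z$.

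Suppose that $\alpha$ is an automorphism of $\Gamma$, and $F$ a permutation of $Z^*$ with $F(\gamma xq)=\alpha(\gamma)F(x)q$ for $\gamma\in\Gamma$ and $q\in P$. Use the identity on the other members of $\cY$. Lemma \ref{Pieces}, applied to $F$ and $F^{-1}$, gives an automorphism of $B(Y)$ fixing $\bar x$. It shortens $\bar y$ provided that $F$ decreases the distances between finitely many given points of $Z$.

Suppose that $Z=L_E$, and let $\Gamma_0$ be the stabilizer of a point $x_0o\in Z$. The exponents $p$ for which $c^p$ fixes $Z$ realize every system of residues modulo the standard integers that occurs in $\ZZ$. So every translation of $Z$ is induced by some $c^p$ with $p$ divisible by all of them. Choosing a complement in this $\mathbb Q$-vector space gives $\Gamma=W\rtimes\Gamma_0$, where $W\cong\R$ acts by translations. Let $\alpha$ be division by $2$ on $W$ and the identity on $\Gamma_0$, and put $F(\gamma x_0q)=\alpha(\gamma)x_0q$.

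Suppose that $Z$ is a surface tree with kernel $C$. Write the given points as $\gamma z_i$, with the $z_i$ in distinct orbits. Apply Fact \ref{Trees}(iv) to a set containing these $\gamma$, and an element outside $C$ of the stabilizer of $z_i$ whenever there is one. On the orbit of a point $xo$ whose stabilizer is larger than $C$, define $F$ by $F(x)=kx$, where $\alpha$ acts on this stabilizer as conjugation by $k\in\Gamma$. For $xo=z_i$ the image is within $\epsilon$ of $z$, since it is the only fixed point of an element which moves $z$ by less than $\epsilon$. By Fact \ref{Basic}(v), all points with stabilizer $C$ have lifts inducing the same embedding of $C$ in $G$. So $F$ may permute their orbits arbitrarily, sending a representative to any point of the target orbit. We send the remaining $z_i$ within $\epsilon$ of $z$. All the given points are then sent within $2\epsilon$ of $z$, which suffices.

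\medskip\noindent\emph{Case 2: some arc of $Y$ is not tame.} Let $\mathcal R$ be the countable set of those $g$ for which $Y\cap g^{-1}Y$ contains a nonperiodic arc. We look for elements $k_p$ ($p\in Y$) and $h_g$ ($g\in\mathcal R$) of $\GG_\lambda$ such that, with $f(p)=k_pp$:
\begin{itemize}
\item[(a)] $k_o=1$ and $f:Y\to T$ is isometric;
\item[(b)] $k_p=k_q$ whenever $[p,q]$ is periodic or lies in $Y_0$;
\item[(c)] $k_{gp}\,g\,k_p^{-1}=h_g$ for $g\in\mathcal R$ and $p\in Y\cap g^{-1}Y$;
\item[(d)] if $J\subset[p,p']$ is a nonperiodic arc at distance more than $3\eta>0$ from $p$ and $p'$, and $g'$ sends $f(p),f(p')$ within $\eta$ of $f(q),f(q')$, then $g'=h_g$ for one of the finitely many $g$ with $gJ\subset Y$;
\item[(e)] $\sum_i|k_{y_io}\,y_i|<|\bar y|$.
\end{itemize}

These conditions suffice. Put $Y'=f(Y)$ and $F(x)=k_{xo}x$, a bijection $Y^*\to Y'^*$. By (b) and (c), $F$ satisfies the hypothesis of Lemma \ref{Pieces}. To check the same for $F^{-1}$, let $g'F(x)=F(z)$ and $g'F(x')=F(z')$, where $x,x',z,z'$ lie over $p,p',q,q'$. We need $x^{-1}x'=z^{-1}z'$. This is clear if $p=p'$, or if both $[p,p']$ and $[q,q']$ are periodic. By symmetry assume that $[p,p']$ is not periodic. For each large enough interior subarc $J$, (d) gives $g'=h_g$. By (c), $g$ agrees on $J$ with the isometry $[p,p']\to[q,q']$, and $g$ does not depend on $J$. So $gp=q$ and $gp'=q'$, and (c) gives $gx=z$ and $gx'=z'$. The resulting isomorphism fixes $\bar x$ by (b) and shortens $\bar y$ by (e).

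Once lifts of the points of $Y$ are chosen, (a)--(e) form a small set of definable conditions. By saturation it is enough to satisfy finitely many of them, and (a) only up to a given error. Let $g_1,\dots,g_n$ be the elements of $\mathcal R$ involved. Let $Q\subset Y$ be a finite set containing $o$, $\bar xo$, $\bar yo$, the points involved, and the endpoints of the arcs $J$ and $gJ$ in (d). Write $\rho:\Phi\to\GG_\lambda$ for $\gamma_j\mapsto g_j$.

\medskip\noindent\emph{Claim.} There is $l>0$ such that for each $\epsilon>0$ we can find a $\Phi$-tree $R$, a $\rho$-equivariant morphism $\pi:R\to B(Y)o$, and a lift $r:Q\to R$ which increases distances by at most $\epsilon$ and satisfies $r(g_jp)=\gamma_jr(p)$ when both sides are defined. Moreover $R$ has a family of \emph{chosen} open edges, forming finitely many orbits without inversions and containing no branch point and no point of $r(Q)$, such that:
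\begin{itemize}
\item each chosen edge maps isometrically onto the interior of a nonperiodic arc;
\item chosen edges have total length at least $l$ in some segment $[r(o),r(y_io)]$;
\item they avoid $[r(p),r(q)]$ whenever $[p,q]$ is tame.
\end{itemize}

\noindent\emph{Proof of the Claim.} Take $R_0$ from Fact \ref{Trees}(i), and subdivide its edges at the orbits of $Q$ and at midpoints. Some vertex tree $\tilde Z$ contains an arc of a segment $[o,y_io]$ which is not tame. Let $l$ be the length of this arc. If $\tilde Z$ is an edge, take $R=R_0$ and choose its orbit.

Otherwise the image $Z$ of $\tilde Z$ is indecomposable under the image $\Gamma$ of its stabilizer. So no arc of $Z$ is tame, and by Lemma \ref{MaxSurf} it is not a surface tree. Mark the finitely many orbits of points of $Z$ which come from attaching points of $\tilde Z$ or from translates of $Q$. Apply Lemma \ref{Dicho} to their stabilizers. For each marked orbit with trivial stabilizer in $\bar\Gamma$, enlarge the action by a free factor $\Z$ fixing one of its points. Each marked point is now the fixed point of a conjugate of a factor, so it has a canonical lift to the simplicial trees of Fact \ref{Trees}(iii). Distances between these lifts converge to the distances in $Z$, since both are half the translation length of a product of two elliptic elements.

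In such a simplicial tree keep the convex hull of the lifts of the marked points of $Z$, and compose the map with the projection to $Z$. Then shrink or collapse the edges so that the map can be straightened to an isometry on each. Substitute the resulting tree for $\tilde Z$ and its translates in the graph of actions, and choose all its edges, after subdividing at midpoints. Since $Y$ crosses only finitely many translates of $\tilde Z$, the claim follows.

\medskip
Fix a small $\theta>0$, and then $\epsilon$ much smaller than $\theta l$. Write $B=B(Y)$. Let $e$ represent an orbit of chosen edges, and let $K$ be the finite pointwise stabilizer of $\pi(e)$. By Fact \ref{Basic}(v), the middle part of $\pi(e)$ of proportion $\theta$ is $[x_1o,x_2o]$, where $x_1,x_2\in B$ induce the same isomorphism of $K$ onto a subgroup $C$ of $G$. Thus $u_e=x_1^{-1}x_2$ centralizes $C$. The centralizer of $C$ in $G$ is not virtually cyclic, for otherwise the same construction would show that all interior subarcs of $\pi(e)$ are periodic. Let $C_e$ be the group $C_1$ of Lemma \ref{Generic}. Multiplying $x_2$ by a standard element centralizing $C$, we may assume that $u_e$ centralizes $C_e$. Choose the elements $\tau_e$ one after the other by that lemma, with $d(o,\tau_eo)=\frac12d(o,u_eo)$, so that no translate of $[o,\tau_eo]$ overlaps $Y$ or the arcs chosen before.

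Reduced words in $B$ and the $\tau_e$ then trace geodesics in $T$. So $\hat B=\gen{B,\tau_e}$ is the multiple HNN extension in which $\tau_e$ centralizes $C_e$. The convex hull $\hat T$ of $\hat Bo$ is the union of the $\hat B$-translates of $Bo$ and of the $[o,\tau_eo]$, and these do not overlap one another. Any element of $\GG_\lambda$ which maps an arc of $\hat T$ into $\hat T$ lies in $\hat B$. Let $\psi:\hat B\to B$ be the retraction $\tau_e\mapsto u_e$. It induces an equivariant $2$-Lipschitz map $\psi:\hat T\to Bo$.

Delete from $R$ the middle parts of all chosen edges, and define a locally constant function $k$ on what remains. It equals $1$ at $r(o)$, and it is multiplied on the right by $\rho(\gamma)x_1\tau_ex_2^{-1}\rho(\gamma)^{-1}$ on crossing the deleted part of $\gamma e$. This is well defined because $x_1\tau_ex_2^{-1}$ centralizes $K$. The map $s\mapsto k(s)\pi(s)$ extends affinely to $\hat\pi:R\to\hat T$, which halves the deleted parts and satisfies $\psi\hat\pi=\pi$. Put $k_p=k(r(p))$ and $h_{g_j}=k(\gamma_jr(o))g_j$. Then $f=\hat\pi r$ and $\psi(h_{g_j})=g_j$.

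Conditions (b) and (c) hold by construction. Condition (e) holds because we gain $\theta l/2$ and lose at most $\epsilon$ for each $y_i$. Next, $d(f(p),f(q))\le d(p,q)+\epsilon$. Applying $\psi$ to $[f(p),f(q)]$ shows that $d(p,q)$ exceeds $d(f(p),f(q))$ by at most the length deleted from $[r(p),r(q)]$. This gives (a) up to a small error.

Let $g'$ be as in (d). It maps $[f(p),f(p')]$, less two ends of length $\eta$, into $[f(q),f(q')]$. So $g'\in\hat B$. The element $g=\psi(g')$ sends $p,p'$ within $2\eta$ of $q,q'$, whence $gJ\subset Y$. Write $J=[a,b]$ and let $\hat Y$ be the convex hull of $f(Q)$. Both $g'$ and $h_g$ map all of $[f(a),f(b)]$ into $\hat Y$, except possibly for two small ends. The convex hull of $r(Q)$ has almost the same total length as $Y$, which it covers. So $\pi$ on this hull, and hence $\psi$ on $\hat Y$, is injective over the complement of a set of small measure. The translates of the $[o,\tau_eo]$ also take up only a small part of $[f(a),f(b)]$. These errors all tend to $0$ with $\theta$ and $\epsilon$. As $\psi(g'z)=\psi(h_gz)$ for all $z$, we find $z\in\hat Bo$ with $g'z=h_gz$. The stabilizer of $z$ is a $\hat B$-conjugate of $P$, on which $\psi$ is injective. So $g'=h_g$, which proves (d).
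\end{proof}

\section{Descent through the scales, and the proof of the main theorem}\label{SecDescent}

Corollary \ref{Convex} moves a solution of a formula into a given convex group, up to short pieces. One can repeat this with the pieces, but the scales are not well ordered. We first show that the descent terminates for systems of equations, and then reduce arbitrary formulas to that case.

A \emph{ball} is one of the groups $\GG_\mu$ or $P_\mu$, including $G$. For a tight $H$, let $\hat H$ be the group given by Proposition \ref{Comb} in situation (I), with $A=H$ and $\cN=\GG$. It is the amalgam of $H$ with the groups $E\in\cE$ along the $E\cap H$. It is tight, and it is closed if $H$ is convex.

\begin{lemma}\label{Ball}
If $K$ is closed and $Q$ is a ball, then $\gen{K,Q}=K*_{K\cap Q}Q$, and this group is closed. For each ball $Q'\ge Q$ we have $\gen{K,Q}\cap Q'=\gen{K\cap Q',Q}$.
\end{lemma}
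\begin{proof}
Suppose that $k_1q_1\cdots k_mq_m=1$ with $k_i\in K\setminus Q$, $q_i\in Q\setminus K$, and $m\ge1$ minimal. At the scale $\max|k_i|$ the $q_i$ are short, and this closed path backtracks between two consecutive long letters. The subword between them makes $T_K$ overlap itself, so it lies in $K$. This gives a shorter relation. Hence the group is the amalgam. For the same reason, a reduced word outside $Q$ traces a geodesic at the scale of its longest letter. This proves the last statement, from which convexity and the condition on overlaps follow.

For (T1), let $\rho=|S|$. We may assume $Q\le\GG_\rho$, and we consider the Bass--Serre tree of $\gen{K_\rho,Q}$. If $S$ fixes a vertex, we use (T1) in $K$ or in $Q$. Otherwise conjugate so that the vertex $Q$ lies in the minimal subtree of $\gen S$, and let $\lambda$ be the new length of $S$. If $S$ fixed a point of $T_\lambda$, it would lie in a conjugate of $\gen{K\cap P_\lambda,Q}$. The Bass--Serre subtree of this conjugate would contain the vertex $Q$, forcing $S\subset P_\lambda$. This is absurd, so $\|S\|\approx\lambda$.
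\end{proof}

\begin{lemma}\label{Extend}
Let $H$ be convex and tight, and let $Q$ be a ball. Every homomorphism $\alpha:Q\to\GG$ fixing $H\cap Q$ extends to a homomorphism on $\gen{\hat H,Q}$ fixing $H$. If $\alpha$ is an automorphism of $Q$, the extension can be taken to be an automorphism which preserves the intersection with each larger ball.
\end{lemma}
\begin{proof}
Let $E\in\cE$ have frame $(F,c)$. If $c\notin Q$, then $E\cap Q\le H$ by Lemma \ref{Prim}, and we use the identity on $E$. Otherwise $\alpha$ fixes the frame. There is a standard $m$ such that all $m$th powers in the centralizer of $c$ lie in $c^\ZZ$. Writing $p=mq+r$, we see that $\alpha(c^p)=c^{p+\delta(p)}$ whenever $c^p\in Q$. The map $\delta$ is additive and vanishes on $\Z$, so its values lie in the divisible part of $\ZZ$. Extend it by $0$ on $\{p:c^p\in H\}$, and then to $\ZZ$ by divisibility. If $\alpha(Q)=Q$, we do this so that $c^{\delta(p)}\in Q$ for all $p$. Then $fc^p\mapsto fc^{p+\delta(p)}$ is an endomorphism of $E$ fixing $E\cap H$, and it is an automorphism if $\alpha$ is.

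These maps define an endomorphism of $\hat H$. It agrees with $\alpha$ on $\hat H\cap Q$, by Proposition \ref{Comb}(b). Now apply Lemma \ref{Ball}.
\end{proof}

A formula is \emph{Diophantine} if it is positive and existential. An inequation is the negation of such a formula, and so is any finite conjunction of such negations.

\begin{proposition}\label{Equations}
Let $K$ be closed. Consider a finite system of equations over $K$, a Diophantine formula $D$ over $K$, and conditions $|y|\ls b_y$ on some of the unknowns. If the equations, the conditions and $\neg D$ have a common solution in $\GG$, they have one in $K$.
\end{proposition}
\begin{proof}
The argument below is run twice, first without $D$ and then with it. The first run gives the following claim, which is needed only in the second.

\medskip\noindent\emph{Claim.} Let $Q$ be a ball and suppose that $\neg D(\bar a)$ holds. There is a Diophantine $D'$ over $K\cap Q$ such that $\neg D'(\bar a)$ holds, and $\neg D'$ implies $\neg D$ for tuples in $Q$.

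\noindent\emph{Proof of the Claim.} Choose a small convex tight $H\le K$ containing the parameters of $D$. We may enlarge $Q$ to a ball $P_\mu$ with the same intersection with $H$, so that $Q$ is an intersection of definable sets. If the claim fails, saturation gives $\bar q\in Q$ satisfying $D$, such that each Diophantine formula over $H\cap Q$ true of $\bar q$ is true of $\bar a$. By saturation again, there is a homomorphism $Q\to\GG$ over $H\cap Q$ sending $\bar q$ to $\bar a$. Extend it by Lemma \ref{Extend}. By the first run, $D(\bar q)$ has witnesses in the closed group $\gen{\hat H,Q}$. Their images witness $D(\bar a)$, a contradiction.

\medskip
The \emph{length} of an equation is its number of occurrences of unknowns. After adding unknowns, all lengths are at most $3$. We use induction, for all $K$ at once, on the number of equations of length $3$, then on the number of unknowns, then on the number of bounded unknowns. If at any point the solution at hand gives an unknown a value in $K$, we substitute it and conclude by induction. So we assume that this does not occur.

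Form a graph whose vertices are the two \emph{ends} of each unknown. Each coefficient standing between cyclically consecutive unknowns of an equation, even a trivial one, labels an edge joining the corresponding ends. A change of variable $y\mapsto uyu'$ with $u,u'\in K$ multiplies the labels at the ends of $y$. We allow such changes for unbounded $y$ only. Choose a maximal forest in which each tree contains at most one end of a bounded unknown, and make its labels trivial. In each component of the graph with no such end, conjugate by (T1) so that the set $S$ of labels satisfies $|S|\ls\|S\|$. Let $\lambda$ be the maximal length of a label.

Suppose that the largest bound $b$ satisfies $b\gtrsim\lambda$. Apply the Claim to $\GG_b$, replace $K$ by $K_b$, discard this bound, and use induction. If there is no bound and $\lambda$ is finite, apply the Claim to $G$ and use that $G$ is elementary in $\GG$.

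So we may assume that $\lambda$ is a scale and that all bounds are $\ll\lambda$. Put $P=P_\lambda$ and $K_0=K\cap P$. By the Claim we may assume that $D$ is over $K_\lambda$. By Corollary \ref{Convex} there is a solution, with the same values for the bounded unknowns, in the convex group $\gen{K_\lambda,P}=K_\lambda*_{K_0}P$. Write the value of each unknown in reduced form
\[
y=d_0q_1d_1\cdots q_md_m,\qquad d_i\in K_\lambda,\quad q_i\in P,\quad m\ge1,
\]
with $y=q_1$ if $y$ is bounded.

Each equation gives a geodesic bigon or triangle in the Bass--Serre tree, with corners at vertices of type $K_\lambda$. At each vertex of type $P$ on it, the sides passing through give a relation among the corresponding $q_i$, with coefficients in $K_0$. This relation has length $3$ at the centre of a triangle, and length $2$ elsewhere. At the other vertices we get relations among constants. Together these relations imply the equation. Regard the $q_i$ as new unknowns. Then every solution of the new system over $K_0$ yields a solution of the old system.

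We claim that some triangle has its centre at a vertex of type $K_\lambda$. If not, the two sides at each corner start with the same edge. Attach the points $d_0o$ and $d_m^{-1}o$ of $T_\lambda$ to the two ends of $y$. Then each label sends the point at one end of its edge to the point at the other. The ends of bounded unknowns carry the point $o$. So in a component containing such an end all points equal $o$, and all labels are short. In any other component all points are equal and the labels fix this point, so that $|S|\ls\|S\|\ll\lambda$. This contradicts the definition of $\lambda$.

The new system therefore has fewer equations of length $3$. Express $D$ in terms of the $q_i$, apply the Claim to $P$, and use the induction hypothesis for the closed group $K_0$.
\end{proof}

We now prove Theorem \ref{Tight}, by induction on quantifier complexity. For the rest of the section we assume that $\Pi_k$ formulas are absolute between $\GG$ and all its tight subgroups. This is trivial for $k=0$. We must show that a satisfiable $\Pi_k$ formula $\phi(\bar y)$ over a tight group $H$ has a solution in $H$. We may assume that $H$ is small.

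\begin{lemma}\label{Back}
If $\phi$ has a solution in $\hat H$, it has one in $H$. Moreover, it suffices to treat the case where $H$ is small and convex.
\end{lemma}
\begin{proof}
Write the solution in terms of elements of $H$ and powers $c_E^{p}$ of the frame generators. For each $E$, an automorphism of $(\ZZ,+)$ fixing $Z_E=\{p:c_E^p\in H\}$ induces an automorphism of $\hat H$ over $H$, which preserves $\phi$. So only the types of the exponents over the $Z_E$ matter, and by compactness only a finite part of these types. A pure subgroup of $\ZZ$ containing $1$ is elementary, so the exponents can be chosen in the $Z_E$.

For the second statement, take a small model $\cN\ge H$ and the group $H^+\le\hat H$, full in $\cN$, given by Proposition \ref{Comb}. We check that fullness passes to elementary extensions of the pair $(\cN,H^+)$. Density is the existence of $\epsilon$-approximate midpoints for every $\epsilon$. The condition on overlaps is first order for overlaps of any fixed proportion.

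Finally, (T1) holds with constants depending only on the number of elements of $S$. For $S\subset G$ this is Fact \ref{Basic}(ii). Otherwise work at the scale $|S|$. If $S$ fixes no point, density gives $x\in H^+$ with $|x|\le2|S|$ and $|S^x|\le2\|S\|$. If $S$ fixes a point, it fixes a point of the orbit, by (T1). By density it then fixes a point $xo$ with $x\in H^+$ and $|x|\le|S|$. Now $S^x$ is short, and (T1) followed by the previous cases changes $x$ only by a short element.

Let $(\cN',H')$ be a small $\aleph_1$-saturated elementary extension of the pair, with $\cN'$ a model. Then $H'$ is tight and convex. A solution in $H'$ gives one in $H^+$, and hence one in $H$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Tight}]
Let $H$ be small, convex and tight. An \emph{$H$-scale} is a scale comparable to the length of an element of $H$. A \emph{gap above $\rho$} is a scale $b\gg\rho$ such that $b\ll\lambda$ for every $H$-scale $\lambda\gg\rho$. Gaps exist by saturation, and they are not $H$-scales.

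We construct increasing finite tuples of variables $\bar x_n\supset\bar y$, nondecreasing numbers $\nu_n$, increasing countable tight groups $H^n\le H$ and $Q^n\le\GG_{\nu_n}$, and increasing satisfiable conditions
\[
\theta_n=\phi\wedge\alpha_n\wedge\beta_n .
\]
Here $\alpha_n$ is a finite conjunction of equations and negated Diophantine formulas over $H^n\cup Q^n$. The condition $\beta_n$ imposes bounds $|x|\le b$ on some variables, where $b$ is a scale but not an $H$-scale. We start with $\theta_0=\phi$, $\nu_0=1$ and $Q^0=G$, with the parameters of $\phi$ in $H^0$. A \emph{term} is a word in the variables and the elements of $H^n\cup Q^n$. There are three kinds of tasks, and we arrange that each possible task is performed infinitely often.

\emph{Task 1.} Given a Diophantine formula in some terms, add its equations, with new variables as witnesses, if this is consistent with $\theta_n$. Otherwise add its negation.

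\emph{Task 2.} Given a finite set $S$ of terms, choose a solution of $\theta_n$ for which $\lambda=|S|$ is minimal.
\begin{itemize}
\item[(a)] Suppose that $\lambda\gg\nu_n$ and $S\subset\gen{H_\lambda,P_\lambda}$, so that $\lambda$ is an $H$-scale. We \emph{record} each element of $S$. If $S$ fixes no point of $T_\lambda$, we also record $g$ and $g^2$ for some hyperbolic $g\in\gen S$.

To record an element, write it without backtracking as $q_0d_1q_1\cdots d_mq_m$, with the $d_i\in H_\lambda$ long and the $q_i$ short. This is possible since $H$ is convex. Add this equation, with new variables for the $q_i$, and bound these variables by a gap above their present lengths. We call $|q_i|\ll\lambda$ their \emph{shortness condition}. It follows from the bound, even when the bound is only satisfied up to a standard factor.

Add also inequations which forbid backtracking at each $q_i$. Finitely many over $H$ suffice. Indeed, the short elements mapping one germ of $T_H$ at $o$ to another form a finite subset of $H$ if the germs are not periodic, by (T3). If the germs are periodic, these elements are the short solutions of an equation $qc'^{\,m'}q^{-1}=c^{m}$ with $c,c'\in H$, by (T4).
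\item[(b)] Otherwise put $\nu_{n+1}=\max(\nu_n,\lambda)$, put the present values of $S$ in $Q^{n+1}$, and add equations fixing these values. If $\lambda\gg\nu_n$, we call this step a \emph{jump}.
\end{itemize}

\emph{Task 3.} Given $S$, perform Task 2. If case (a) occurs, with value $\lambda$, add a variable $z$ bounded by a gap above $\lambda$, and then perform Task 2 for $S^z$.

Let $p$ consist of all the $\alpha_n$ and all the shortness conditions. It includes neither $\phi$ nor the bounds. The length of a recorded term is the same in all realizations of $p$, up to an infinitesimal relative error.

\medskip\noindent\emph{Claim 1.} For every realization of $p$, the group $N$ of values of the terms is tight.

\noindent\emph{Proof of Claim 1.} By Task 1, each true Diophantine formula over $N$ has witnesses in $N$. This gives purity in (T4) as soon as $N$ contains a frame $(F,c)$. Indeed, let $c^{nt}\in N$ with $n$ standard. Take $m$ as in the proof of Lemma \ref{Extend} and a standard $r\equiv t \pmod m$. Some $x\in N$ commuting with $c$ satisfies $(x^mc^r)^n=c^{nt}$, and then $x^mc^r=c^t$.

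Consider (T1) for $S$. If $S$ is contained in some $Q^n$, it holds there. Otherwise $|S|\gg\nu_n$ for all $n$, and Task 3 provides $z$. By minimality and Fact \ref{Basic}(ii), $|S^z|\ls\|S\|$ in the solution used for that task. This remains true in $N$, because either the value of $S^z$ was fixed or a hyperbolic element was recorded. Later $z$ itself is either fixed in some $Q^n$, or recorded at an $H$-scale below its bound. In both cases $|z|\ls|S|$.

Fix a scale $\lambda$. If $\lambda\ls\nu_n$ for some $n$, then $N_\lambda=\bigcup_nQ^n_\lambda$. So (T2), (T3) and the part of (T4) about lines hold at this scale. Otherwise let $H'=\bigcup_nH^n$. Every long element of $N$ is recorded. So each segment between points of $N_\lambda o$ is a concatenation of $N_\lambda$-translates of segments $[o,do]$ with $d\in H'$. Hence (T2) and the part of (T4) about lines follow from the same properties of $H'$.

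Let $g$ be as in (T3). Subdivide the arc so that each part, and its image, lies in one of these translates. If some part is not periodic, then $g\in N$ by (T3) for $H'$. If all parts are periodic, two of them lie in distinct lines, with frame generators $c_1,c_2\in N$. For a suitable standard $m$, both $gc_i^mg^{-1}$ lie in $N$. So some $g'\in N$ conjugates the $c_i^m$ in the same way. Then $g'^{-1}g$ has finite order and centralizes $c_1$, so it lies in $N$ by purity. Thus $g\in N$.

Finally let $g\in N$ have infinite order. By (T1) we may assume $|g|\ls\|g\|$. If $g$ is primitive, Lemma \ref{Prim} gives a frame in $N$. If not, its axis in $T_{|g|}$ is a periodic line in $T_N$. This completes the proof of (T4) and of the claim.

\medskip
Since $p$ decides every equation, the groups $N$ of two realizations are isomorphic by the map which matches terms. They are tight, so this map preserves $\phi$. Some realization satisfies all the $\theta_n$, hence $p$ implies $\phi$. By compactness there is $n_0$ such that
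\begin{equation}\label{cert}
\alpha_{n_0}\text{ and the shortness conditions on }\bar x_{n_0}\text{ imply }\phi .
\end{equation}

\noindent\emph{Claim 2.} There is no jump.

\noindent\emph{Proof of Claim 2.} Otherwise choose a jump after stage $n_0$ or, failing that, the last jump. Say it occurs at stage $n$, for the set $S$, with value $\lambda$. Then $\nu_m\approx\lambda$ for some $m>\max(n,n_0)$.

Take a solution of $\theta_m$, and keep the values of the variables whose bounds are $\ls\lambda$. Proposition \ref{Equations} gives a solution of $\alpha_m$ in the closed group $\gen{\hat H,\GG_\lambda}$ in which the other bounded variables satisfy $|x|\ls b$. It satisfies $\phi$ by \eqref{cert}, and $S$ has the value fixed at the jump. We will turn it into a solution of $\theta_n$ with $|S|<\lambda$, contradicting minimality.

Let $\mu$ be a gap above $\lambda$ which is $\ll$ all the bounds $b\gg\lambda$ in $\beta_n$. Let $U$ consist of $H_\lambda$, $Q^n$, and the values of the variables with bounds $\ll\lambda$. Then $U$ lies in the convex group $B=\gen{H_\lambda,P_\lambda}$, and $S$ does not. If $\lambda$ is an $H$-scale, no bound is comparable to $\lambda$, and Corollary \ref{Convex} gives a shorter realization of $tp(S/U)$. If $\lambda$ is not an $H$-scale, then $B=P_\lambda$. In this case consider $S$ together with the variables whose bounds are comparable to $\lambda$. Their type over $U$ is realized in $P_\lambda$, by Corollary \ref{Convex} and saturation.

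The group $P_\mu$ is elementary in $\GG$ and is a countable intersection of definable sets, so it is saturated. In both cases the new realization is therefore the image of the old one under an automorphism of $P_\mu$ over $U$. Since $H\cap P_\mu=H_\lambda$, Lemma \ref{Extend} extends it to an automorphism of the closed group $\gen{\hat H,P_\mu}$ over $H$. This automorphism preserves $\phi$ by the induction hypothesis, and it preserves $\alpha_n$ by Proposition \ref{Equations}. The new solution has $|S|<\lambda$ and satisfies the bounds $b\ls\lambda$. It still satisfies $|x|\ls b$ for the other bounds.

We now treat the remaining bounds in increasing order. None of them is an $H$-scale. So we can repeat the second case above with $b$ in place of $\lambda$, adding $S$ to $U$. This moves the variables with bounds comparable to $b$ into $P_b$, and fixes $S$ and the variables with smaller bounds. After finitely many steps all of $\beta_n$ holds, and the claim is proved.

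\medskip
By Claim 2, $Q^n=G$ for all $n$, so $\alpha_{n_0}$ is over $H$. By Proposition \ref{Equations} it has a solution in $\hat H$ with $|x|\ls b$ for each bounded variable. This solution satisfies $\phi$ by \eqref{cert}, and Lemma \ref{Back} gives a solution in $H$.
\end{proof}

Together with Proposition \ref{Reduction}, this proves Theorem \ref{Main}.

\begin{remark}
A hyperbolic group, and in particular a free group of finite rank, remains stable when expanded by a finite group $\Lambda$ of automorphisms and by predicates for all its subgroups of finite index. Indeed $\Gamma=G\rtimes\Lambda$ is hyperbolic. If $\Gamma_0$ is a normal subgroup of finite index and $V$ is a finite faithful $\Gamma/\Gamma_0$-module, then the pair $(\Gamma,\Gamma_0)$ is interpretable in the hyperbolic group $V\rtimes\Gamma$.
\end{remark}

\end{document}
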